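\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,shuffle}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\hA}{{\widehat{\mathcal A}}}
\newcommand{\hS}{{\widehat{\mathcal S}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\mA}{\mathsf A}
\newcommand{\mP}{\mathsf P}
\newcommand{\mU}{\mathsf U}
\newcommand{\kk}{{\boldsymbol k}}
\newcommand{\bh}{{\boldsymbol h}}
\newcommand{\bl}{{\boldsymbol l}}
\newcommand{\bz}{{\boldsymbol z}}
\newcommand{\pp}{{\boldsymbol p}}
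\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\dens}{\overline{\delta}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Li}{Li}

\title[Supercongruences of unbounded order]
{Supercongruences of unbounded order and generalized finite multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The refined Kaneko--Zagier conjecture predicts which congruences among multiple harmonic sums hold modulo all powers of $p$.
We study such congruences for the $p$-th Taylor coefficients of arbitrary $G$-functions.
We show that they all come from identities, and that in the absence of an identity the exponent of $p$ is bounded outside a set of primes of arbitrarily small logarithmic density.
As applications, we prove the linear independence of generalized finite multiple polylogarithms at rational points, and one implication of the refined Kaneko--Zagier conjecture on an algebra of series containing the shuffle, reversal and duality relations.
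\end{abstract}

\maketitle

\section{Introduction}

Kaneko and Zagier \cite{KZ} conjectured that the congruences modulo $p$ among the multiple harmonic sums $H_{p-1}(\kk)$ are governed by real multiple zeta values.
A refinement by Jarossay \cite{Jar}, Rosen \cite{Ros19} and Ono--Seki--Yamamoto \cite{OSY} makes the same prediction for congruences modulo all powers of $p$, that is, for relations in Rosen's ring $\hA$.
Takeyama and Tasaka \cite{TT} obtained both sides of the refined conjecture as limits of multiple harmonic $q$-sums, and so produced relations that hold on both sides.
In this paper we take up the opposite task, which is to show that there are no unexpected relations in $\hA$.

The reversal, duality and cyclic sum formulas of \cite{TT} all come from identities between finite sums whose length need not be prime.
We prove that this is forced in great generality.
Call $(u_n)$ a \emph{$G$-sequence} if $\sum u_nw^n$ is a $G$-function.
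Multiple harmonic sums, binomial sums and linear recurrence sequences are examples.
Our main result, Theorem \ref{thm:main}, has two consequences.
First, if a $G$-sequence does not vanish eventually on any reduced residue class, then
\begin{equation}\label{eq:intro1}
\lim_{T\to\infty}\dens\big(\{p \mid u_p\equiv0 \bmod p^T\}\big)=0,
\end{equation}
where $\dens$ is the upper logarithmic density.
Second, for $G$-sequences $u^{(i)}$ and $c_i\in\Q((t))$,
\begin{equation}\label{eq:intro2}
\sum_i c_i(\pp)\,u^{(i)}_\pp=0\ \text{ in }\hA[\pp^{-1}]
\end{equation}
holds if and only if it follows from identities $\sum_i f_i(n)u^{(i)}_n=0$ with $f_i\in\Q(t)$ on reduced residue classes.
Since $G$-sequences form a ring, this describes all algebraic relations.
It is an analogue in $\hA$ of the Siegel--Shidlovskii theorem in the form given by Beukers \cite{Beu}.

In \S2 we recall the conjecture and the known non-vanishing results, which concern a few individual sequences.
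In \S3 we state the main theorem and deduce \eqref{eq:intro1} and the criterion for \eqref{eq:intro2}.
In \S4 we apply it to finite multiple polylogarithms and to the refined Kaneko--Zagier conjecture.
We obtain the implication from $\hA$ to $\hS$ on an explicit algebra of series; the conjecture for arbitrary series remains open.
The main theorem is proved in Appendix \ref{app}.

\subsection*{Notation}
We put $\N=\Z_{\ge0}$, and $p,q$ always denote primes.
For a vector, a matrix or a polynomial, $v_p$ is the least $p$-adic valuation of its entries or coefficients.
For a set $\cP$ of primes, let
\[
\dens(\cP)=\limsup_{R\to\infty}\frac1{\log R}\sum_{p\in\cP,\ p\le R}\frac{\log p}{p}.
\]
As in \cite{TT}, an index $\kk=(k_1,\dots,k_d)$ has weight $\wt(\kk)=\sum k_i$ and depth $\dep(\kk)=d$.
We write $\overline\kk$ for its reversal, $\kk^\vee$ for its Hoffman dual, $\kk_a=(k_1,\dots,k_a)$, $\kk^a=(k_{a+1},\dots,k_d)$ and $b\binom\kk\bl=\prod_i\binom{k_i+l_i-1}{l_i}$.

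\section{The refined Kaneko--Zagier conjecture}

\subsection{$\hA$-MZV}
Rosen \cite{Ros15} introduced the $\Q$-algebra
\[
\hA=\varprojlim_T\Big(\prod_p\Z/p^T\Z\Big/\bigoplus_p\Z/p^T\Z\Big).
\]
Let $\pp$ be the class of $(p)_p$.
We regard $\hA[\pp^{-1}]$ as a $\Q((t))$-algebra through $t\mapsto\pp$.
A family $(a_p)_p$ of rational numbers with $v_p(a_p)$ bounded below defines an element of $\hA[\pp^{-1}]$, which is zero exactly when $v_p(a_p)\to\infty$.
The \emph{$\hA$-MZV} $\zeta_\hA(\kk)$ is the class of $(H_{p-1}(\kk))_p$, where
\[
H_{n-1}(\kk)=\sum_{n>m_1>\dots>m_d>0}\frac1{m_1^{k_1}\cdots m_d^{k_d}}.
\]

\subsection{$\hA$-MZV vs.\ $\hS$-MZV}
Let $\mathcal Z$ be the algebra of multiple zeta values and $\zeta^*$ the stuffle regularized value.
The \emph{$\hS$-MZV} is
\[
\zeta_\hS(\kk)=\sum_{a=0}^{\dep(\kk)}(-1)^{\wt(\kk_a)}\sum_{\bl\in\N^a}t^{\wt(\bl)}\,b\binom{\kk_a}{\bl}\zeta^*(\overline{\kk_a+\bl})\,\zeta^*(\kk^a)\in(\mathcal Z/\pi^2\mathcal Z)[[t]].
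\]
Let $\mathfrak H^1$ be the $\Q$-vector space with basis $y_\kk$, equipped with the stuffle product $*$ and the shuffle product $\shuffle$.
Both $\zeta_\hA$ and $\zeta_\hS$ extend to continuous $\Q((t))$-algebra maps on $(\mathfrak H^1((t)),*)$.

\begin{conjecture}[{see \cite[\S3.4]{TT}}]\label{conj}
Let $\mathbf c=\sum_{l\ge0}t^lc_l$, where $c_l\in\mathfrak H^1$ has weight $k+l$.
Then $\zeta_\hA(\mathbf c)=0$ if and only if $\zeta_\hS(\mathbf c)=0$.
\end{conjecture}

Let $y^\star_\kk$ be the sum of the $y_\bh$ over all $\bh$ obtained from $\kk$ by changing some, or none, of the commas into plus signs. Put
\[
\mathbf r(\kk,\bh)=\sum_{\bl\in\N^{\dep(\kk)}}t^{\wt(\bl)}\,b\binom\kk\bl y_{(\overline{\kk+\bl},\bh)},\qquad
\mathbf d(\kk)=\sum_{l\ge0}t^l\,y^\star_{(\{1\}^l,\kk)}\quad(\kk\ne\varnothing).
\]
Both maps vanish on the elements
\begin{equation}\label{eq:known}
y_\kk\shuffle y_\bh-(-1)^{\wt(\kk)}\mathbf r(\kk,\bh)\qquad\text{and}\qquad \mathbf d(\kk)+\mathbf d(\kk^\vee).
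\end{equation}
The first is the shuffle relation of Jarossay and Seki (see \cite[\S1]{OSY}), and its case $\bh=\varnothing$ is the reversal formula.
The second is the duality formula of Seki \cite{Sek19} and Hirose (see \cite[\S5.2]{TT}).

\subsection{Non-vanishing: an overview}
Seki \cite{Sek26} derived Conjecture \ref{conj} from linear independence conjectures for real and finite multiple zeta values.
Until recently, even the infinitude of primes with $2^{p}\not\equiv2\bmod p^2$ was known only conditionally, for example under the $abc$ conjecture \cite{Sil}.
Matsusaka \cite{Mat} then proved that a non-zero finite multiple zeta value of positive weight exists.
Bachmann \cite{Bac} proved that there are infinitely many non-Wolstenholme and non-Wieferich primes.
Positive proportions of these primes, and of non-Wall--Sun--Sun primes, are obtained in \cite{NW,Oga,Nis}.

These results reach the best possible modulus, by estimates tailored to each sequence.
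Our theorem does not specify the modulus, but it covers every $G$-sequence and almost all primes.

\section{$G$-sequences in $\hA$}

\subsection{Definition of $G$-sequences}

\begin{definition}
A sequence $(u_n)_{n\ge0}$ in a number field is a \emph{$G$-sequence} if it satisfies a non-zero linear recurrence with polynomial coefficients, and both the conjugates of $u_n$ and the common denominator of $u_0,\dots,u_n$ grow at most exponentially.
\end{definition}

This class is closed under sums, termwise products, partial sums and substitutions $n\mapsto an+b$.
It contains $\alpha^n$ for algebraic $\alpha$ and, by a classical lemma of Siegel, the ratios $(\alpha)_n/(\beta)_n$ of Pochhammer symbols with $\alpha,\beta\in\Q_{>0}$.

We use the following theorems of Andr\'e, Bombieri, the Chudnovskys and Katz (see \cite[\S3]{And} and \cite{DGS}).
The minimal differential operator of a $G$-function is a $G$-operator.
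A $G$-operator has only regular singularities, with rational exponents, and its solutions in $\overline\Q[[w]]$ are $G$-functions.
A product of $G$-operators is a $G$-operator.

\begin{lemma}\label{lem:system}
Let $u_n\in\Q^s$ be a column vector of $G$-sequences.
There are $\mA\in GL_r(\Q(x))$, $\mathsf E\in M_{s\times r}(\Q(x))$ and $Y_n\in\Q^r$ such that $Y_{n+1}=\mA(n)Y_n$ for $n\ge0$, $u_n=\mathsf E(n)Y_n$ for large $n$, and the following hold.
\begin{enumerate}
\item[(a)] There is a product $\Delta$ of $g\ge1$ factors $ax+b$ with $a,b\in\Z_{>0}$ such that the entries of $\Delta\mA^{\pm1}$ lie in $\Z[x]$ and have degree at most $g$.
\item[(b)] Put $\mU_m=\mA(m-1)\cdots\mA(0)$. The entries of all $\mU_m^{\pm1}$ with $m\le n$ have a common denominator $e^{O(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking direct sums, we may assume that $s=1$ and that $u_n$ is not eventually zero.
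Write the minimal operator of $\sum u_nw^n$ as $\mathcal D=\sum_{i=0}^rw^iP_i(w\frac d{dw})$ with $P_i\in\Z[x]$ and $P_0P_r\neq0$.
Then $r\ge1$ and $\sum_iP_i(n-i)u_{n-i}=0$.
The conditions at $0$ and $\infty$ say that $\deg P_i\le\deg P_0=\deg P_r$ and that all roots of $P_0P_r$ are rational.
Take $Y_n=(u_{n+n_0},\dots,u_{n+n_0+r-1})$ with $n_0$ large, and let $\mA$ be the companion matrix.
This gives (a). Running the recurrence backwards gives $\mathsf E$.

If $(v_n)_{n\ge n_0}$ is any solution of the recurrence in $\Q$, then $\mathcal D(\sum v_nw^n)$ is a polynomial.
So $\sum v_nw^n$ is killed by a $G$-operator $(d/dw)^e\mathcal D$.
Hence the entries of $\mU_n$ are $G$-sequences.
So is $(\det\mU_n)^{-1}$, which has the form $\gamma^n\prod_i(\alpha_i)_n/(\beta_i)_n$ with $\gamma\in\Q$ and $\alpha_i,\beta_i\in\Q_{>0}$.
Cramer's rule now gives (b).
\end{proof}

\subsection{From $G$-sequences to $\hA$}
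For a fixed non-zero $Q\in\Z[x]$ we have
\begin{equation}\label{eq:few}
\sum_{0\le i\le2p,\ Q(i)\ne0}v_p(Q(i))=O(1).
\end{equation}
Indeed, for large $p$ at most $3\deg Q$ terms are non-zero, and each is at most $\deg Q+1$.
Taking $Q=\Delta$, we obtain
\begin{equation}\label{eq:lower}
v_p(Y_m)\ge-O(1)\qquad(m\le2p).
\end{equation}
Thus every $G$-sequence $u$ in $\Q$ defines an element $u_\pp=(u_p)_p$ of $\hA[\pp^{-1}]$.

\subsection{From supercongruences to identities}
Let $u_n\in\Q^s$ be a column vector of $G$-sequences and let $c\in\Q((t))^s$ be a row vector.
We consider the congruence
\begin{equation}\label{eq:cong}
c(p)\,u_p\equiv0\mod p^T .
\end{equation}
It means that the valuation is at least $T$ when $c$ is truncated at a sufficiently high order, depending on $T$.
The choice of this order affects only finitely many primes.

\begin{definition}
An \emph{identity on the class $a\bmod M$} is a row vector $f\in\Q(t)^s$ with $f(n)u_n=0$ for all large $n\equiv a\bmod M$.
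We call $c$ \emph{trivial} on this class if it is a $\Q((t))$-linear combination of such identities.
\end{definition}

If $c$ is trivial on a class, then for each $T$ the congruence \eqref{eq:cong} holds for all large primes in the class.
Our main result is a strong converse.

\begin{theorem}\label{thm:main}
For any $u$ and $c$ there is an integer $M_0\ge1$ with the following property.
Let $\cP_T$ be the set of primes $p$ such that \eqref{eq:cong} holds and $c$ is not trivial on the class $p\bmod M_0$.
Then
\[
\lim_{T\to\infty}\dens(\cP_T)=0 .
\]
\end{theorem}

The proof is given in Appendix \ref{app}.

\begin{corollary}\label{cor:bounded}
Let $(u_n)$ be a $G$-sequence in a number field $\Bbbk$.
Suppose that every reduced residue class contains infinitely many $n$ with $u_n\ne0$.
Then for each $\varepsilon>0$ there is $T$ such that, outside a set of primes $p$ with $\dens<\varepsilon$, we have $v_{\mathfrak p}(u_p)<T$ for all primes $\mathfrak p\mid p$ of $\Bbbk$.
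\end{corollary}

\begin{proof}
The coordinates of $u_n$ in a basis of $\Bbbk$ are $G$-sequences, so all $v_{\mathfrak p}(u_p)$ are bounded below.
Hence $v_p(N_{\Bbbk/\Q}u_p)\ge v_{\mathfrak p}(u_p)-O(1)$.
Apply Theorem \ref{thm:main} to the $G$-sequence $N_{\Bbbk/\Q}u_n$ and $c=1$.
\end{proof}

\begin{corollary}\label{cor:relations}
We have $c(\pp)u_\pp=0$ in $\hA[\pp^{-1}]$ if and only if $c$ is trivial on every reduced class modulo $M_0$.
\end{corollary}

\begin{proof}
The primes in a reduced class have logarithmic density $1/\varphi(M_0)>0$.
\end{proof}

\subsection{Application}
Let $\mathrm{Ap}_n=\sum_m\binom nm^2\binom{n+m}m^2$ be the Ap\'ery numbers.
For $p\ge5$, Gessel \cite{Ges} and Mortenson \cite{Mor} proved, respectively,
\[
\mathrm{Ap}_p\equiv5,\qquad
\sum_{m=0}^{p-1}\frac{4m+1}{(-64)^m}\binom{2m}m^3\equiv\Big(\frac{-4}p\Big)p\qquad\mod p^3 .
\]
In each case, the difference of the two sides is the $p$-th term of a $G$-sequence whose absolute value tends to infinity along the odd integers.
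By Corollary \ref{cor:bounded}, the density of the primes for which either congruence persists modulo $p^T$ tends to zero.
The same holds for every supercongruence of Ramanujan type, in which a truncation of a convergent series with $G$-sequence terms is compared with a non-zero multiple of $\chi(p)p^k$, where $\chi$ is a Dirichlet character and $k\ge1$.
It also holds for $\binom{ap}{bp}\equiv\binom ab$ with $a>b>0$, and for $a^p\equiv a$ with $a\ge2$.

\section{Relations among $\hA$-MZVs and their variants}

\subsection{Finite multiple polylogarithms}
For $\bz\in(\C^\times)^{d}$, put
\[
H_{n-1}(\kk;\bz)=\sum_{n>m_1>\dots>m_d>0}\frac{z_1^{m_1}\cdots z_d^{m_d}}{m_1^{k_1}\cdots m_d^{k_d}},
\]
with the value $1$ for the empty index.

\begin{lemma}\label{lem:indep}
Let $v_n=\sum f_{a,\kk,\bz}(n)\,a^nH_{n-1}(\kk;\bz)$ be a finite sum over distinct triples $(a,\kk,\bz)$ with $a\in\C^\times$, where the polynomials $f_{a,\kk,\bz}$ are not all zero.
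Then $v_n\neq0$ for infinitely many $n$.
If all $a$ and $z_i$ have absolute value $1$, then $\limsup|v_n|^{1/n}\ge1$.
\end{lemma}

\begin{proof}
With $\theta=w\,d/dw$, the series $V=\sum_{n\ge1}v_nw^n$ equals
\[
\sum f_{a,\kk,\bz}(\theta)\Big(\frac{aw}{1-aw}\Li_\kk(az_1w,z_2,\dots,z_d)\Big).
\]
Up to sign, each $\Li_\kk$ is a hyperlogarithm in $w$, and for fixed $a$ its word determines $(\kk,\bz)$.
Hyperlogarithms with distinct words are linearly independent over $\C(w)$ (see \cite[\S5]{Bro}).
Take one of the largest weight that occurs.
Its coefficient in $V$ is a non-empty sum of terms $f(\theta)\frac{aw}{1-aw}$ with $f\ne0$ and distinct $a$, so it has a pole.
Hence $V$ is not a polynomial.

In the second case, the singularities of $V$ in $\C^\times$ lie on the unit circle, and $V$ has moderate growth at infinity.
If its radius of convergence exceeded $1$, it would be entire and hence a polynomial.
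\end{proof}

\begin{theorem}\label{thm:polylog}
The elements $(a^pH_{p-1}(\kk;\bz))_p$ of $\hA$, where $a\in\Q_{>0}$, $\kk$ is an index and $\bz\in(\Q^\times)^{\dep(\kk)}$, are linearly independent over $\Q((\pp))$.
In particular, so are the $\hA$-MZVs.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:relations}, a relation gives a non-zero identity on the class $1\bmod M_0$.
Clear its denominators and multiply it by $\sum_{\omega^{M_0}=1}\omega^{n-1}$.
The result vanishes for all large $n$.
Since $a\omega$ determines $a$ and $\omega$, this contradicts Lemma \ref{lem:indep}.
\end{proof}

\subsection{From $\hA$-MZV to $\hS$-MZV}
We say that $\mathbf g\in\mathfrak H^1((t))$ has \emph{growth} $\rho>0$ if $\zeta_\hA(\mathbf g)=g_\pp$ for a $G$-sequence with $|g_n|^{1/n}\to\rho$.
For example, expanding
\begin{gather*}
\binom{2p}p=2\prod_{0<m<p}\Big(1+\frac pm\Big),\\
\mathrm{Ap}_p=1+\binom{2p}p^2+\sum_{0<m<p}\frac{p^2(p+m)^2}{m^4}\prod_{0<i<m}\Big(1-\frac{p^2}{i^2}\Big)^2
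\end{gather*}
in powers of $p$ gives series of growth $4$ and $(1+\sqrt2)^4$.

\begin{theorem}\label{thm:KZ}
Let $\mathbf g_1,\dots,\mathbf g_s$ have multiplicatively independent growths, where $s\ge0$.
Let $\mathfrak C$ be the $\Q((t))$-subalgebra of $(\mathfrak H^1((t)),*)$ generated by $\mathfrak H^1$, the $\mathbf g_i$, and all $\mathbf r(\kk,\bh)$ and $\mathbf d(\kk)$.
Then the kernel of $\zeta_\hA$ on $\mathfrak C$ is the ideal generated by the elements \eqref{eq:known}.
In particular,
\[
\zeta_\hA(\mathbf c)=0\ \Longrightarrow\ \zeta_\hS(\mathbf c)=0\qquad(\mathbf c\in\mathfrak C).
\]
\end{theorem}

\begin{proof}
We work modulo this ideal.
Each $\mathbf r(\kk,\bh)$ is congruent to an element of $\mathfrak H^1$, and $\mathbf d(1)\equiv0$.
If $\wt(\kk)\ge2$, then one of $\kk,\kk^\vee$ has the form $(1,\bh)$, and $t\,\mathbf d(1,\bh)=\mathbf d(\bh)-y^\star_\bh$.
By induction on the weight, each $\mathbf d(\kk)$ is congruent to an element of $\mathfrak H^1[t^{-1}]$.
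So every $\mathbf c\in\mathfrak C$ is congruent to a finite $\Q((t))$-linear combination of products of a $y_\kk$ with a monomial in the $\mathbf g_i$.

Suppose that $\zeta_\hA(\mathbf c)=0$ and that some coefficient of this combination is non-zero.
Corollary \ref{cor:relations} gives a non-zero identity among the corresponding sequences on the class $1\bmod M_0$.
Distinct monomials in the $\mathbf g_i$ have distinct growths.
So the coefficient $\sum_\kk f_\kk(n)H_{n-1}(\kk)$ of the largest monomial that occurs decays exponentially on this class.
After clearing denominators and multiplying by $\sum_{\omega^{M_0}=1}\omega^{n-1}$, we contradict Lemma \ref{lem:indep}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} says nothing about a prescribed small exponent $T$, so it does not prove the non-vanishing of any finite multiple zeta value modulo $p$.
Its proof also needs exponential bounds on heights, so it does not apply to Wilson's congruence.
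\end{remark}

\appendix

\section{Proof of Theorem \ref{thm:main}}\label{app}

By Lemma \ref{lem:system}, we may replace $u$ by $Y$, and $c$ by $\ell=t^\nu c\,\mathsf E(t)\in\Q[[t]]^r$ for a suitable $\nu\in\N$.
Indeed, \eqref{eq:cong} implies the same congruence for $\ell$ and $Y$.
Moreover, if $\ell$ is trivial on a class then so is $c$, because taking preimages under $\mathsf E$ commutes with extension of scalars.
We may assume that $\ell\ne0$.
For $n\in\N$ put
\[
\mA_n(t)=\mA(t+n-1)\cdots\mA(t)\in GL_r(\Q[[t]]),\qquad \ell_n(t)=\ell(t)\mA_n(t)^{-1}.
\]

Since $Y_{n+p}=\mA_n(p)Y_p$, the congruence says that the arc $t\mapsto(n+t,\ell_n(t))$ passes, at $t=p$, very close to the hyperplane orthogonal to $Y_{n+p}$.
We construct a polynomial that vanishes along many of these hyperplanes.
Its first non-zero Taylor coefficient along a suitable arc is then divisible by all the primes in question, and we compare this with the size of the coefficient.

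Extrapolating an auxiliary function along prime differences goes back to Perelli and Zannier \cite{PZ}.
A direct comparison of this kind depends on the growth rate of $Y_n$.
We remove that dependence by combining two choices.
The order of vanishing along the $m$-th hyperplane is proportional to $1/m$ over a long range of $m$.
The arcs are indexed by multiples of an integer $M$ with $\varphi(M)/M$ small, so that only the hyperplanes with $\gcd(m,M)=1$ are needed.

\subsection{The variety swept out by the arcs}
Let $X=(X_1,\dots,X_r)$ be a row of variables and let $S=\Q(x)[X]$, graded by the degree in $X$.
For $F\in S$ put
\[
\sigma F=F(x+1,X\mA(x)^{-1}),\qquad F\ev n=F(n+t,\ell_n(t))\in\Q((t)).
\]
Then $\sigma$ is a ring automorphism, $\sigma^nF=F(x+n,X\mA_n(x)^{-1})$ and $(\sigma F)\ev n=F\ev{n+1}$.

Let $I_M$ be the ideal generated by the forms $F$ with $F\ev n=0$ for all $n\in M\N$.
We have $\sigma^MI_M\subset I_M$, and equality follows by counting dimensions in each degree.
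Since $S$ is noetherian, we can choose $M_0$ such that $I=I_{M_0}$ is maximal among these ideals.
Then $I_M=I$ for all multiples $M$ of $M_0$.
The next lemma is of a kind familiar in difference Galois theory \cite{PS}.

\begin{lemma}\label{lem:prime}
The ideal $I$ is prime, and $\Q(x)$ is algebraically closed in $\mathcal K=\operatorname{Frac}(S/I)$.
\end{lemma}

\begin{proof}
The forms with $F\ev0=0$ generate a prime ideal containing $I$.
It contains a minimal prime $\mathfrak q$ of $I$, which is homogeneous.
As $\sigma^{M_0}$ permutes the minimal primes of $I$, we have $\sigma^M\mathfrak q=\mathfrak q$ for some multiple $M$ of $M_0$.
Then $\mathfrak q\subset I_M=I$, so $I$ is prime.

The algebraic closure of $\Q(x)$ in $\mathcal K$ is a finite extension on which $\sigma^{M_0}$ acts.
Its branch points on the affine line form a finite set stable under a translation, so there are none.
Hence the extension is $\Bbbk(x)$ for a number field $\Bbbk$.
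Since $\mathcal K$ is purely transcendental over its subfield of degree zero, each $\alpha\in\Bbbk$ is a quotient $F/G$ of forms of equal degree.
Choose $n\in M_0\N$ with $G\ev n\ne0$.
Then $F\ev n/G\ev n\in\Q((t))$ is a root of the minimal polynomial of $\alpha$, so $\alpha\in\Q$.
\end{proof}

By Noether normalization, there are linear forms $z=(z_0,\dots,z_d)$ in $\Z[X]$, algebraically independent modulo $I$, such that $S/I$ is finite over $\Q(x)[z]$.
Let $D=[\mathcal K:\Q(x,z)]$ and let $y$ be a column of $r$ new variables.
The characteristic polynomial of $Xy\in\mathcal K(y)$ over $\Q(x,z,y)$ has coefficients in the integrally closed ring $\Q(x)[z,y]$.
Multiply the norm of $Xy$ by a suitable non-zero element of $\Z[x]$.
By the Cayley--Hamilton theorem, we obtain $N\in\Z[x,z,y]$, homogeneous of degree $D$ in $z$, and $Q\in\Z[x,X,y]$ such that
\begin{equation}\label{eq:norm}
N(x,z,y)\equiv(Xy)\,Q(x,X,y)\mod I[y].
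\end{equation}
Call $m$ \emph{good} if $\ell$ is not trivial on the class $m\bmod M_0$.

\begin{lemma}\label{lem:content}
For all large good $m$, the form $N(m,z,Y_m)$ is non-zero, and $v_p(N(m,z,Y_m))\le O(1)$ uniformly for $p\ge m/2$.
\end{lemma}

\begin{proof}
Let $\mP$ be a matrix over $\Z[x]$ with linearly independent rows and with kernel $\{y\in\Q(x)^r\mid Xy\in I\}$.
Since $\sigma^{M_0}I=I$, we have $\mP(x+M_0)\mA_{M_0}(x)=\mathsf B(x)\mP(x)$ for an invertible matrix $\mathsf B$ over $\Q(x)$.
So $Y'_m=\mP(m)Y_m$ satisfies $Y'_{m+M_0}=\mathsf B(m)Y'_m$ for large $m$.

The vector $\ell$ annihilates the kernel of $\mP(t)$, so it is a $\Q((t))$-linear combination of the rows of $\mP(t)$.
Hence $Y'_m$ does not vanish eventually on any good class.
By the recurrence, $Y'_m\ne0$ for all large good $m$.
Running the recurrence back to a fixed index and using \eqref{eq:few}, we get $v_p(Y'_m)\le O(1)$.

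By Lemma \ref{lem:prime}, $\mathcal K\otimes_{\Q(x)}\overline{\Q(x)}$ is a field.
Suppose that $y\in\overline{\Q(x)}{}^{\,r}$ satisfies $N(x,z,y)=0$ identically in $z$.
Then $Xy$ has norm zero in this field, so it is zero there, and $\mP y=0$.
By the Nullstellensatz, there are $e\ge1$ and $0\ne\Delta_1\in\Z[x]$ such that each $\Delta_1\cdot(\mP y)_i^e$ lies in the ideal of $\Z[x,y]$ generated by the coefficients of $N$ as a polynomial in $z$.
Substitute $(x,y)=(m,Y_m)$ and use \eqref{eq:few} and \eqref{eq:lower}.
\end{proof}

For large good $m$, let $N_m\in\Z[z]$ be a primitive form proportional to $N(m,z,Y_m)$.
By Lemma \ref{lem:system}, its coefficients are $e^{O(m)}$ in absolute value.
The next lemma is the only place where the congruence is used.

\begin{lemma}\label{lem:local}
There is an integer $c_0\ge1$ with the following property.
Fix $T$. Let $p\in\cP_{T+c_0}$ be large, and let $n\in M_0\N$ satisfy $n\le p/c_0$.
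Then $\ell_n\bmod t^T$ is $p$-integral, and $N_{n+p}(z(\ell_n(t)))$ is divisible by $t-p$ in $\Z_{(p)}[t]/(t^T)$.
\end{lemma}

\begin{proof}
Put $m=n+p$, which is good.
Let $\ell^\flat$ be a truncation of $\ell$ of order at least $T+c_0$, high enough to define the congruence.
It is $p$-integral for large $p$.
If $c_0$ is large, then $p\nmid\Delta(i)$ for $0\le i<n$.
So $\xi=\ell^\flat\mA_n^{-1}$ lies in $\Z_{(p)}[[t]]^r$, and
\[
\xi\equiv\ell_n\mod t^{T+c_0},\qquad \xi(p)Y_m=\ell^\flat(p)Y_p\equiv0\mod p^{T+c_0}.
\]
By \eqref{eq:norm},
\[
N(n+t,z(\xi),y)-(\xi y)\,Q(n+t,\xi,y)\in t^{T+c_0}\,\Z_{(p)}[[t]][y].
\]
Put $t=p$ and $y=Y_m$.
By \eqref{eq:lower} and Lemma \ref{lem:content}, the series $f=N_m(z(\xi))$ satisfies $v_p(f(p))\ge T+c_0-O(1)$, with a constant independent of $T$ and $c_0$.
For large $c_0$ this is at least $T$.
The claim follows because $\Z_{(p)}[t]/(t^T,t-p)=\Z/p^T\Z$.
\end{proof}

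\subsection{Denominators}
As in Fel'dman's work on linear forms in logarithms \cite{Fel}, we use integer-valued polynomials.
For $L\ge1$ and $T\ge2$ put
\[
\Omega(L,T)=\prod_{q\le L/T}q^{T\lfloor\log_qL\rfloor}\prod_{q>L/T}q^{v_q(L!)}.
\]

\begin{lemma}\label{lem:Omega}
Let $P$ be an integer-valued polynomial of degree at most $L$, and let $\Omega=\Omega(L,T)$.
Then $\Omega P$ is $p$-integral for $p>L/T$, and $\Omega P(n+t)\bmod t^T$ has integer coefficients for all $n\in\Z$.
Moreover, $\log\Omega\le L(\log T+C_0)+O_T(1)$ with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
We have $L!\,P\in\Z[x]$.
Also, $P(n+t)$ is a $\Z$-linear combination of $1$ and the polynomials $\binom t\alpha=\frac t\alpha\prod_{0<i<\alpha}(\frac ti-1)$ with $1\le\alpha\le L$.
So its coefficient of $t^k$ has $q$-adic valuation at least $-k\lfloor\log_qL\rfloor$.
This proves both integrality statements.
Finally,
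\[
\log\Omega\le T\pi(L/T)\log L+L\sum_{L/T<q\le L}\frac{\log q}{q-1},
\]
and the estimates of Chebyshev and Mertens give the bound.
\end{proof}

\begin{lemma}\label{lem:arcs}
For $T\ge2$ and $n\in\N$, there is $\omega_n\in\Q[t]$ with $\omega_n(0)\ne0$, which is $p$-integral for all $p>n$, such that $\omega_n\mA_n^{-1}\bmod t^T$ has integer coefficients of absolute value at most $\exp(Cn\log T+O_T(1))$.
Here $C$ depends only on $\mA$.
\end{lemma}

\begin{proof}
Take $\omega_0=1$ and let $n\ge1$.
By Lemma \ref{lem:system}(a),
\[
\mathsf C(t)=n!^{-g}\,\Delta(t)\cdots\Delta(t+n-1)\,\mA_n(t)^{-1}
\]
is a polynomial matrix of degree at most $gn$, bounded by $e^{O(n)}$ on $|t|=1$.
For $0\le m\le gn$ we have $\mA_n(m)^{-1}=\mU_m\mU_{m+n}^{-1}$.
Also, $n!$ divides $a^n\prod_{0\le i<n}(a(m+i)+b)$.
By Lemma \ref{lem:system}(b), there is a positive integer $D_n=e^{O(n)}$ such that $D_n\mathsf C(m)$ is integral for these $gn+1$ consecutive values of $m$.
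So $D_n\mathsf C$ is integer-valued.
Define $\omega_n$ by $\omega_n\mA_n^{-1}=\Omega(gn,T)D_n\mathsf C$ and apply Lemma \ref{lem:Omega}.
\end{proof}

\subsection{A zero estimate}
The following is a difference analogue of Shidlovskii's lemma.
We have no control over the size of the constant $e_0$ below.
The maps $\phi$ ensure that this constant does not enter the later estimates.

\begin{proposition}\label{prop:zero}
Fix a multiple $M$ of $M_0$ and $B\ge1$, and let $K=\dim S_B$.
There are constants $e_0,c_1$ and a finite set $\Phi$ of $\Q[[t]]$-linear maps $\Q[[t]][X]_B\to\Q[[t]]$ with the following property.
Let $F\in\Q[x][X]_B\setminus I$ have degree at most $L$ in $x$, and let $J,T_1$ be positive integers with $JT_1>KL+c_1$.
Then there are $n\in M\N$ with $n<(J+K)M$, an integer $0\le e\le e_0$ and $\phi\in\Phi$ such that
\[
F\ev n=t^e\,\phi\big(F(n+t,X\mA_n(t)^{-1})\big)\not\equiv0\mod t^{e+T_1}.
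\]
\end{proposition}

\begin{proof}
In this proof $n$ ranges over $M\N$.
Let $O_n$ be the local ring of $\Q[x]$ at $x=n$.
For a subspace $W\subset S_B$, put $W_n=W\cap O_n[X]_B$.
This is a direct summand of $O_n[X]_B$.
Call $W$ \emph{stable} if $\sigma^MW=W$.
In that case $\sigma^nW_n=W_0$, because $\mA_n^{\pm1}$ has no pole at $0$.
Hence
\[
e(W)=\min\{\operatorname{ord}_tG\ev n\mid G\in W_n\}
\]
does not depend on $n$. It is infinite exactly when $W\subset I$.

Let $W^{(e)}$ be the stable subspace of all $G\in S_B$ with $\operatorname{ord}_tG\ev n\ge e$ for all large $n$.
A basis of $W$ is a basis of $W_n$ for large $n$.
So a stable $W$ lies in $W^{(e)}$ if and only if $e(W)\ge e$.
The decreasing chain $W^{(e)}$ is constant from some $e_0$ on, and then $W^{(e_0)}\subset I$.
For $0\le e\le e_0$, consider the map $G\mapsto t^{-e}G\ev0$ from $W^{(e)}_0$ to $\Q[[t]]$.
Extend it by zero on a complement, and then $\Q[[t]]$-linearly with $x=t$.
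Call the result $\phi_e$, and let $\Phi=\{\phi_0,\dots,\phi_{e_0}\}$.

Now let $W$ be the smallest stable subspace containing $F$, and let $e=e(W)$.
Then $e\le e_0$ because $F\notin I$.
Since $\sigma^nF\in W^{(e)}_0$, the stated equality holds with $\phi=\phi_e$ for every $n$.

The forms
\[
F_i=\big(\Delta(x)\cdots\Delta(x+MK-1)\big)^B\sigma^{Mi}F\qquad(0\le i<\dim W)
\]
are a basis of $W$.
Their coefficients are polynomials of degree at most $L+gBMK$.
So their coefficient matrix has a non-zero maximal minor $\Theta$ of degree at most $KL+c_1$, where $c_1=gBMK^2$.
By Cramer's rule, $\Theta W_n\subset\sum_iO_nF_i$.

Suppose that $\operatorname{ord}_tF\ev n\ge e+T_1$ for all $n<(J+K)M$.
For $n<JM$ we then have $\operatorname{ord}_tF_i\ev n\ge e+T_1$ for all $i$, so $\Theta$ vanishes to order at least $T_1$ at $n$.
This gives $\deg\Theta\ge JT_1$, a contradiction.
\end{proof}

\subsection{The auxiliary polynomial}
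Fix a multiple $M$ of $M_0$ and put $\eta=\sqrt{\varphi(M)/M}$.
Then fix an integer $\Lambda\ge M$, sufficiently large in terms of $M$ and the data above, and put
\[
B=\Lambda^2,\qquad T_1=\Lambda^{2r+4}.
\]
Finally, let $R$ be sufficiently large in terms of all of these, and put
\[
L=\lfloor\eta R\rfloor,\qquad \Omega=\Omega(L,T_1),\qquad \mathcal H=R\,(\eta\log\Lambda+1).
\]
From now on, $C$ denotes constants that are \emph{independent of $M$, $\Lambda$ and $R$}.
Lemma \ref{lem:Omega} gives $\log\Omega\le C\mathcal H$.

Let $\mathcal M$ be the set of good integers $m\in[R/\Lambda,2R]$ prime to $M$, and put $j_m=\lfloor2R/m\rfloor$.
Then $1\le j_m\le2\Lambda$ and
\begin{equation}\label{eq:sums}
\sum_{m\in\mathcal M}j_m^2\le5\Lambda R,\qquad
\sum_{m\in\mathcal M}j_m^2\,m\le4R^2\sum_{m\in\mathcal M}\frac1m\le10\,\eta^2R^2\log\Lambda .
\end{equation}

\begin{proposition}\label{prop:aux}
There are integers $a_{\alpha\beta}$, not all zero, with $|a_{\alpha\beta}|\le e^{C\mathcal H}$, such that
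\[
F=\Omega\sum_{0\le\alpha<L}\ \sum_{|\beta|=B}a_{\alpha\beta}\binom x\alpha z^\beta
\]
lies in the ideal $\big((x-m)^{j_m},N_m^{j_m}\big)$ of $\Q[x,z]$ for every $m\in\mathcal M$.
\end{proposition}

\begin{proof}
We use Siegel's lemma in the following form, which follows from \cite{BV} and Hadamard's inequality.
If $E<U$ integral linear forms in $U$ unknowns have Euclidean lengths at most $h_1,\dots,h_E$, where $h_i\ge1$, then they have a non-trivial common integral zero with entries at most $(h_1\cdots h_E)^{1/(U-E)}$ in absolute value.

Here $U=LK_0$, where $K_0=\binom{B+d}d$ is the rank of $\Z[z]_B$.
The sublattice $\Gamma_m=N_m^{j_m}\Z[z]_{B-Dj_m}$ has corank at most $dDj_mK_0/B$.
Its covolume is at most $\exp(Cj_mmK_0)$, and hence so is the covolume of its orthogonal lattice.
By Minkowski's second theorem, $\Gamma_m\otimes\Q$ is cut out by linearly independent integral forms whose lengths have product at most $\exp(Cj_mmK_0+O_\Lambda(1))$.

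We require each of these forms to vanish on the coefficient of $t^i$ in $F(m+t,z)$, for $0\le i<j_m$.
By \eqref{eq:sums}, the total number of equations satisfies
\[
E\le\frac{dDK_0}B\sum_mj_m^2\le\frac{5dDRK_0}\Lambda\le\frac U2 .
\]
Each equation is the tensor product of one of the forms with the vector of the coefficients of $t^i$ in $\Omega\binom{m+t}\alpha$ for $\alpha<L$.
This vector is integral by Lemma \ref{lem:Omega}, as $j_m\le T_1$.
Its length is at most $\Omega\sqrt L\,2^{3R}$, because $|\binom{m+t}\alpha|\le\binom{m+\alpha}\alpha$ for $|t|=1$.
So there is a solution with
\[
\log\max|a_{\alpha\beta}|\le\frac CL\sum_mj_m^2\,m+\log\big(\Omega\sqrt L\,2^{3R}\big)+O_\Lambda(1).
\]
By \eqref{eq:sums}, this is at most $C\mathcal H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Regard $F$ as an element of $\Q[x][X]_B$.
It does not lie in $I$, since $z_0,\dots,z_d$ are algebraically independent modulo $I$.
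Put $J=\lfloor R/(2M\Lambda^3)\rfloor$.
As $K\le(B+1)^{r-1}\le2\Lambda^{2r-2}$ and $M\le\Lambda$, we have $JT_1>KL+c_1$.
Proposition \ref{prop:zero} gives $n\in M\N$ with $n\le R/\Lambda^3$, together with $e$ and $\phi$.
Let $\gamma$ be the first non-zero coefficient of $F\ev n$.
It occurs in degree less than $T=e_0+T_1$, and $T$ does not depend on $R$.

\smallskip
\emph{The size of $\gamma$.}
Take $\omega_n$ from Lemma \ref{lem:arcs}, applied with $T_1$.
By homogeneity,
\[
\omega_n^B\,t^{-e}F\ev n=\phi\big(F(n+t,X\omega_n\mA_n^{-1})\big).
\]
Modulo $t^{T_1}$, the argument of $\phi$ has integer coefficients by Lemmas \ref{lem:Omega} and \ref{lem:arcs}.
They are at most $e^{C\mathcal H}$ in absolute value, since $Bn\log T_1\le CR$.
Let $b$ be a common denominator for the finitely many maps in $\Phi$ modulo $t^{T_1}$.
Neither $b$ nor $\Phi$ depends on $R$.
Hence
\begin{equation}\label{eq:size}
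\gamma'=b\,\omega_n(0)^B\gamma\ \text{ is a non-zero integer with }\log|\gamma'|\le C\mathcal H .
\end{equation}

\smallskip
\emph{The divisibility of $\gamma$.}
Let $p\in\cP_{T+c_0}$ satisfy $R/\Lambda<p\le R$, and put $m=n+p$.
Then $m$ is good and prime to $M$, and $m\le2p$.
So $m\in\mathcal M$ and $j_m\ge\lfloor R/p\rfloor\ge R/(2p)$.

Since $p>L/T_1$, the polynomial $F$ is $p$-integral.
Since $N_m$ is primitive, Gauss's lemma shows that $F$ lies in the ideal $((x-m)^{j_m},N_m^{j_m})$ of $\Z_{(p)}[x,z]$.
Substitute $x=n+t$ and $X=\ell_n(t)$.
Then $x-m=t-p$, and Lemma \ref{lem:local} applies because $n<p/\Lambda^2$.
So $F\ev n=(t-p)^{j_m}G$ for some $G\in\Z_{(p)}[t]/(t^T)$.
Comparing the first non-zero coefficients, we get $v_p(\gamma)\ge j_m$.
As $p>n$, it follows that $p^{j_m}$ divides $\gamma'$.

\smallskip
Together with \eqref{eq:size}, this gives
\[
\sum_{\substack{p\in\cP_{T+c_0}\\ R/\Lambda<p\le R}}\frac{\log p}p\le\frac2R\log|\gamma'|\le C(\eta\log\Lambda+1)
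\]
for all large $R$.
Summing over $R=\Lambda^i$, we obtain
\[
\dens(\cP_{T+c_0})\le C\Big(\sqrt{\varphi(M)/M}+\frac1{\log\Lambda}\Big).
\]
The right side becomes arbitrarily small if we first choose $M$ divisible by enough primes and then choose $\Lambda$ large.
Since $\dens(\cP_T)$ is non-increasing in $T$, the theorem follows. \qed

\end{document}
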